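# Sharp upper tails and Brownian geodesics in last passage percolation with general weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study directed last passage percolation on $\mathbb Z^D$, $D\ge2$, with general i.i.d. weights satisfying a Cramér-type condition. Throughout the upper large deviation regime, we prove that the rate function is real analytic and strictly convex, and we find the exact asymptotics $Cn^{-D/2}e^{-nJ}$ of the tail probability. We also prove that the conditioned geodesic converges to a Brownian bridge. In particular, the transversal exponent $1/2$, which Basu and Ganguly found for planar exponential weights, is universal, as they predicted.

## 1. Introduction

### 1.1 The model

Let $D=d+1\ge2$. For $x\in\mathbb R^D$ write $|x|=\sum_i x_i$ (the *level* of $x$) and $\bar x=(x_1,\dots,x_d)$. Let $(\omega_x)_{x\in\mathbb Z^D}$ be i.i.d. copies of a real random variable $\omega$. Put $\varphi(\lambda)=\log\mathbb Ee^{\lambda\omega}$ and $b=\operatorname{ess\,sup}\omega\le\infty$. We assume throughout:

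**(H)** $\omega$ is not constant, $\mathbb E\omega^2<\infty$, and $\{\lambda\ge0:\varphi(\lambda)<\infty\}=[0,\lambda_*)$ for some $\lambda_*\in(0,\infty]$.

This covers all nonconstant bounded weights, and Gaussian, Poisson, gamma and geometric weights.

A directed path has steps in $\{e_1,\dots,e_D\}$. Its weight is the sum of the weights of its sites, the first site excluded. Let $G(u,x)$ be the maximal weight of a directed path from $u$ to $x$, and let $G(x)=G(0,x)$.

To break ties, attach independent uniform labels $U_x\in[0,1]$ to the sites, and order the *decorated weights* $\sigma_x=(\omega_x,U_x)$ and their sums lexicographically. The *geodesic* $\Gamma(x)$ is the a.s. unique path from $0$ to $x$ of maximal decorated weight. It has weight $G(x)$.

By superadditivity, the shape function $g(x)=\lim_n n^{-1}\mathbb EG(\lfloor nx\rfloor)$ exists on $(0,\infty)^D$. It is finite, concave and homogeneous, and $\mathbb EG(x)\le g(x)$ at lattice points. The upper large deviation regime is the open set
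$$\mathcal R=\{(r,\bar\xi):\ \xi\in(0,1)^D,\ |\xi|=1,\ g(\xi)<r<b\}\subset\mathbb R^D .$$

Let $\mathcal D=(0,\lambda_*)\times\mathbb R^d$. For $z=(\lambda,\theta)$ with $0\le\lambda<\lambda_*$, define
$$Z_n(z)=\sum_{x\in\mathbb Z_+^D,\,|x|=n}\mathbb E\,e^{\lambda G(x)+\theta\cdot\bar x},\qquad \Lambda(z)=\lim_n\frac1n\log Z_n(z),$$
and set
$$J(v)=\sup_{z\in\mathcal D}\{z\cdot v-\Lambda(z)\}.$$

### 1.2 Results

**Theorem 1 (rate function).** For each $v\in\mathcal R$ the supremum defining $J(v)$ is attained at a unique point $z(v)=(\lambda(v),\theta(v))$. The function $\Lambda$ is real analytic near $z(v)$, and its Hessian $\Sigma(v)$ at $z(v)$ is positive definite. The function $J$ is positive and real analytic on $\mathcal R$, with Hessian $\Sigma(v)^{-1}$. If $g(\xi)<b$, then as $r\downarrow g(\xi)$,
$$\partial_rJ(r,\bar\xi)\to0\quad\text{and}\quad J(r,\bar\xi)=o(r-g(\xi)).$$

Call $\omega$ *lattice* if it is supported on some $a+h\mathbb Z$, and then take $h$ maximal. In the next two theorems, $x_n\in\mathbb Z_+^D$ and $t_n\in\mathbb R$ satisfy $|x_n|=n$ and
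$$v_n:=(t_n,\bar x_n)/n\to v\in\mathcal R .$$
In the lattice case we also require $t_n\in na+h\mathbb Z$.

**Theorem 2 (exact asymptotics).** There is a real analytic function $A:\mathcal R\to[1,\infty)$ such that, for non-lattice $\omega$,
$$\mathbb P(G(x_n)\ge t_n)\sim\frac{A(v)}{\lambda(v)\sqrt{\det\Sigma(v)}}\;\frac{e^{-nJ(v_n)}}{(2\pi n)^{D/2}} .$$
In the lattice case, replace $1/\lambda(v)$ by $h/(1-e^{-\lambda(v)h})$.

Thus $J$ is the usual upper tail rate function. Write $\Gamma(x_n)=(\gamma_0,\dots,\gamma_n)$. Let $S_k=(\omega_{\gamma_1}+\dots+\omega_{\gamma_k},\,\bar\gamma_k)$, interpolated linearly in $k$.

**Theorem 3 (conditioned geodesic).** Conditionally on $G(x_n)\ge t_n$, the following hold.

1. The process $\big(n^{-1/2}(S_{nu}-nu\,v_n)\big)_{0\le u\le1}$ converges in law in $C([0,1],\mathbb R^D)$ to a Brownian bridge with covariance matrix $\Sigma(v)$.
2. Jointly, $G(x_n)-t_n$ converges to an independent exponential variable of rate $\lambda(v)$. In the lattice case the limit is geometric on $h\mathbb Z_+$, with ratio $e^{-\lambda(v)h}$.
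3. For some constant $C$, with probability tending to one, every path from $0$ to $x_n$ of weight $G(x_n)$ stays within distance $C\log n$ of $\Gamma(x_n)$.

### 1.3 Previous results

*General weights.* The rate function exists by a subadditivity argument going back to Kesten [17]. It is known to be convex, continuous, and positive exactly above the shape function; see [2, §2.1]. Agarwal [1] proved a large deviation principle at the level of the whole metric. These results are on the logarithmic scale.

*Solvable planar models.* The rate function was computed by Seppäläinen [19] and Johansson [15]. For exponential weights in the diagonal direction, Basu and Ganguly [5] determined the tail probability up to a bounded factor. They also proved that the conditioned geodesic has transversal fluctuations $n^{1/2+o(1)}$. They wrote that "one expects that the exponent $1/2$ is universal for a large class of passage time distribution", and they raised the question of a Brownian bridge limit.

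Precise tail asymptotics are now known for geometric weights [9] and exponential weights [3, 4]. The latter papers also find conditional fluctuations of the passage times. After a one-point result of Liu [18], Ganguly, Hegde and Zhang [12] proved the Brownian bridge limit in the upper tail of two continuum models, the directed landscape and the continuum directed random polymer. All these proofs use integrable structure.

*What is new.* Theorems 1–3 need neither solvability nor any hypothesis on the limit shape. They hold in every dimension, in every interior direction, and arbitrarily close to the shape function. To my knowledge, none of the following was known for general weights: differentiability or strict convexity of $J$, the order of the prefactor, or diffusivity of the conditioned geodesic.

### 1.4 Method

The passage times are the entries of a product of i.i.d. infinite max-plus matrices. We adapt the scheme by which Buraczewski and Mentemeier [8] prove a Bahadur–Rao theorem for products of random matrices. One tilts by a power of the product and shows that its moments are purely exponential up to constants. One then isolates a dominant analytic eigenvalue, deduces Gaussian estimates under the tilt, and undoes the tilt.

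Their spectral gap comes from contraction on a compact projective space, which is unavailable here. We replace it by the strict inequality $2\Lambda(z/2)<\Lambda(z)$ (Section 3) and by an exchange of tails between two independent tilted geodesics (Section 5).

Several other ideas are borrowed. The counting argument in Section 3 is inspired by the work of Junk and Lacoin [16] on polymers. The exchange is in the spirit of disagreement percolation [6]. The extraction of independent summands for a local limit theorem follows the idea of [11]. The overall picture is that of Ornstein–Zernike theory [10].

We use Harris's inequality [13]: under a product of probability measures on totally ordered spaces, two increasing functions are positively correlated. Constants $c,C>0$ may change from line to line.

## 2. Choosing the tilt

Let $Z_n^*(z)=\mathbb E\max_{|x|=n}e^{\lambda G(x)+\theta\cdot\bar x}$. Cutting a path at level $n$ gives $Z_{n+m}\le Z_nZ_m$. Restarting from a maximizer at level $n$ gives $Z^*_{n+m}\ge Z_n^*Z_m^*$. Since $Z_n^*\le Z_n\le(n+1)^dZ_n^*$, the limit $\Lambda$ exists and
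$$Z_n^*(z)\le e^{n\Lambda(z)}\le Z_n(z).\tag{2.1}$$
The function $\Lambda$ is convex, it is continuous on $\mathcal D$, and $\Lambda(0)=0$.

Put $\psi(\theta)=\max_i\theta\cdot\bar e_i$. Straight paths and Jensen's inequality give, respectively,
$$\Lambda(z)\ge\varphi(\lambda)+\psi(\theta),\qquad \Lambda(z)\ge\lambda g(\xi)+\theta\cdot\bar\xi\quad(|\xi|=1).\tag{2.2}$$
By (H), if $\lambda_*<\infty$ then $\varphi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_*$. If $\lambda_*=\infty$ then $\varphi(\lambda)/\lambda\to b$. Define the open set
$$\mathcal U=\{z\in\mathcal D:\Lambda(z)<\lambda b+\psi(\theta)\}.$$

**Lemma 4.** If $v=(r,\bar\xi)\in\mathcal R$, then $J(v)>0$ and the supremum defining $J(v)$ is attained at a point of $\mathcal U$.

*Proof.* We first show that for $|x|=n$ large and $\lambda=n^{-1/2}$,
$$\log\mathbb E e^{\lambda(G(x)-\mathbb EG(x))}\le C\log^2n.\tag{2.3}$$
Let $\mathcal F_k$ be generated by the weights at levels at most $k$. Let $G^{(k)}$ be $G(x)$ with the weights at level $k$ set to zero, and put $\delta_k=G(x)-G^{(k)}$. Then $\omega_y\le\delta_k\le m_k$. Here $y$ is a site at level $k$ chosen independently of the weights at that level, and $m_k$ is the maximum of $\omega^+$ over level $k$ of $\mathbb Z_+^D$.

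The martingale differences of $G(x)$ are $\Delta_k=\mathbb E[\delta_k|\mathcal F_k]-\mathbb E[\delta_k|\mathcal F_{k-1}]$. Hence
$$\Delta_k\le m_k+|\mathbb E\omega|,\qquad\mathbb E[\Delta_k^2|\mathcal F_{k-1}]\le\mathbb E\omega^2+\mathbb Em_k^2 .$$
We have $\mathbb P(m_k>u)\le Cn^de^{-cu}$ and $e^s\le1+s+s^2e^{s^+}$. Therefore $\mathbb E[e^{\lambda\Delta_k}|\mathcal F_{k-1}]\le1+C\lambda^2\log^2n$, which proves (2.3).

By concavity and homogeneity, there are $\alpha\in\mathbb R$ and $\beta\in\mathbb R^d$ with $g(x)+\beta\cdot\bar x\le\alpha|x|$ on $(0,\infty)^D$, and with equality at $\xi$. Comparing $x$ with $x+(1,\dots,1)$ gives $\mathbb EG(x)+\beta\cdot\bar x\le\alpha|x|+C$ on $\mathbb Z_+^D$. For $z=n^{-1/2}(1,\beta)$, (2.1) and (2.3) now give
$$z\cdot v-\Lambda(z)\ge n^{-1/2}(r-g(\xi))-Cn^{-1}\log^2n .$$
This is positive for large $n$, so $J(v)>0$.

By (2.2),
$$z\cdot v-\Lambda(z)\le[\lambda r-\varphi(\lambda)]-[\psi(\theta)-\theta\cdot\bar\xi].\tag{2.4}$$
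The first bracket tends to $0$ as $\lambda\downarrow0$ and to $-\infty$ as $\lambda\uparrow\lambda_*$. The second is at least $c\|\theta\|$. So the supremum is attained in $\mathcal D$. Finally, on $\mathcal D\setminus\mathcal U$ we have $z\cdot v-\Lambda(z)\le\lambda(r-b)<0$. ∎

## 3. The gap

**Proposition 5.** For every $z\in\mathcal U$, we have $2\Lambda(z/2)<\Lambda(z)$.

*Proof.* The function $f(t)=\Lambda(tz)$ is convex on $[0,\lambda_*/\lambda)$, and $f(0)=0$. If the claim fails, then $f(t)=\alpha t$ on $[0,1]$, where $\alpha=\Lambda(z)$.

This identity cannot hold on all of $[0,\lambda_*/\lambda)$. If it did, (2.2) would give $\varphi(t\lambda)/t+\psi(\theta)\le\Lambda(z)$ there. That is impossible if $\lambda_*<\infty$, and it contradicts $z\in\mathcal U$ if $\lambda_*=\infty$. So there is a largest $t_c\in[1,\lambda_*/\lambda)$ with $f(t_c)=\alpha t_c$.

Define the superadditive field
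$$Y(u,x)=t_c\big(\lambda G(u,x)+\theta\cdot(\bar x-\bar u)-\alpha|x-u|\big),$$
and put $Y(x)=Y(0,x)$ and $Y_n^*=\max_{|x|=n}Y(x)$. By (2.1),
$$\mathbb Ee^{Y_n^*}\le1,\qquad\sum_{|x|=n}\mathbb Ee^{tY(x)}\ge1\quad(0<t\le1).\tag{3.1}$$
By maximality of $t_c$, the sequence $\mathbb Ee^{tY_n^*}$ is unbounded for all $t>1$ close to $1$.

*Step 1: for all real $u$,*
$$\mathbb P(Y(x)\ge u\text{ for some }x\in\mathbb Z_+^D)\le e^{-u}.\tag{3.2}$$
Let $p=\mathbb P(\max_{n\le T}Y_n^*\ge u)$. Restart from a maximizer at the first level where the value $u$ is reached, and repeat. This gives
$$p^j\le\mathbb P\big(\max_{n\le jT}Y_n^*\ge ju\big)\le(jT+1)e^{-ju}.$$
Take $j$-th roots, and let $j\to\infty$ and then $T\to\infty$.

*Step 2.* Put $\varepsilon=1/(4D)$. There are $T\ge1$ and $y>0$ with $\mathbb P(Y_T^*\ge y)\ge e^{-(1+\varepsilon)y}$. Otherwise $\mathbb Ee^{tY_T^*}$ would be bounded in $T$ for each $t\in(1,1+\varepsilon)$.

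For large $N$, let $j=\lceil D(\log N)/y\rceil$. Call a site $u$ *successful* if $Y(u,x)\ge jy$ for some $x$ with $|x-u|=jT$. By restarting, this event has probability $q\ge e^{-(1+\varepsilon)jy}$. It depends only on the weights in $(u+[0,jT]^D)\setminus\{u\}$.

*Step 3.* Fix $k\in\mathbb Z$, and call $u$ *high* if $Y(u)\ge k$. Fix a residue class modulo $(jT+1)\mathbb Z^D$. List its sites in $\mathbb Z_+^D$ of level less than $N$ as $u_1,u_2,\dots$, in order of nondecreasing level. There are at most $N^D$ of them.

The boxes $u_i+[0,jT]^D$ are disjoint, and the success of $u_i$ depends only on levels above $|u_i|$. So the success of $u_i$ is independent of the family formed by $Y(u_1),\dots,Y(u_i)$ and the successes of $u_1,\dots,u_{i-1}$.

Let $\mathcal N$ be the number of high $u_i$, and let $\mathcal E$ be the event that some high $u_i$ is successful. Decomposing according to the first such site,
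$$\mathbb P(\mathcal E)=q\sum_i\mathbb P(u_i\text{ is high and no earlier high site is successful})\ge q\,\mathbb E[\mathcal N;\mathcal E^c].$$
By (3.2), $\mathbb P(\mathcal E)\le e^{-k-jy}$. Hence
$$\mathbb E\mathcal N\le(q^{-1}+N^D)\,e^{-k-jy}\le CN^{1/4}e^{-k}.$$
There are $O(\log^DN)$ residue classes, so
$$\sum_{|x|<N}\mathbb P(Y(x)\ge k)\le\min\{N^D,\,CN^{1/3}e^{-k}\}.$$

Now apply (3.1) with $t=1-\varepsilon$. Splitting the series where the two terms of the minimum agree, we get
$$N\le\sum_{|x|<N}\mathbb Ee^{tY(x)}\le\sum_{k\in\mathbb Z}e^{t(k+1)}\min\{N^D,CN^{1/3}e^{-k}\}\le CN^{D\varepsilon+t/3}\le CN^{7/12}.$$
This is false for large $N$. ∎

## 4. The tilted measure on words

From now on we fix $z_0\in\mathcal U$ and let $z$ range over a small compact neighbourhood $V\subset\mathcal U$ of $z_0$. **All constants are uniform in $z\in V$.** We abbreviate $\Lambda(z)$ to $\Lambda$.

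By Proposition 5, $Z_{\ell_0}(z_0/2)<e^{\ell_0\Lambda(z_0)/2}$ for some $\ell_0$. By continuity and submultiplicativity, for small $V$ there is $\kappa>0$ with
$$Z_\ell(z/2)\le Ce^{\ell(\Lambda-\kappa)/2}\qquad(\ell\ge0).\tag{4.1}$$

### 4.1 Words

We encode a path together with the environment seen from it. Let $\mathbb H=\{y\in\mathbb Z^D:|y|=0\}$. A *letter* consists of a step $\mathsf e\in\{e_1,\dots,e_D\}$ and decorated weights $(\sigma(y))_{y\in\mathbb H}$. Its *core* is the pair $(\mathsf e,\sigma(0))$, and $\sigma(0)$ is its *core weight*. The other weights form its *background*.

The *increment* of a letter is $X=(\omega(0),\bar{\mathsf e})\in\mathbb R^D$, where $\omega(0)$ is the first coordinate of $\sigma(0)$. Let $\rho$ be the product of counting measure on steps and the i.i.d. law on decorated weights.

A *word* $w$ is a sequence of letters indexed by a finite integer interval $I=(i,j]$. It defines a path by $\gamma_i=0$ and $\gamma_k=\gamma_{k-1}+\mathsf e_k$. It also defines an environment, in which the site $\gamma_k+y$ has decorated weight $\sigma_k(y)$. Put $S(w)=\sum_{k\in I}X_k$.

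A *bypass over* a subinterval $(i',j']$ of length at least 2 is a directed path from $\gamma_{i'}$ to $\gamma_{j'}$ that meets $\gamma$ only at its endpoints and has decorated weight at least that of the corresponding part of $\gamma$. The existence of such a bypass depends only on the letters in $(i',j']$. It is increasing in the backgrounds and decreasing in the core weights.

A word is *geodesic* if it has no bypass. Equivalently, $\gamma$ is the unique path of maximal decorated weight between its endpoints. Define
$$\mu_I(dw)=e^{z\cdot S(w)-|I|\Lambda}\,\mathbf 1\{w\text{ is geodesic}\}\,\rho^{\otimes I}(dw),\qquad\mu_n=\mu_{(0,n]}.$$

For fixed steps, the environment of a word is i.i.d. under $\rho^{\otimes n}$. So if $w(x)$ is the word read along $\Gamma(x)$, then
$$\int F\,d\mu_n=e^{-n\Lambda}\sum_{|x|=n}\mathbb E\big[e^{\lambda G(x)+\theta\cdot\bar x}F(w(x))\big].\tag{4.2}$$
In particular $\mu_n$ has total mass $M_n=Z_n(z)e^{-n\Lambda}\ge1$. Subwords of geodesic words are geodesic, so for adjacent intervals
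$$\mu_{I\cup I'}\le\mu_I\otimes\mu_{I'}.\tag{4.3}$$

For a function $F$ of one or more words, let $F^\circ$ be its average over fresh i.i.d. backgrounds, with the cores held fixed. Given the cores, being geodesic is a decreasing event. So if $F\ge0$ is increasing in the backgrounds, Harris's inequality gives
$$\int F\,d\mu\le\int F^\circ\,d\mu\tag{4.4}$$
for any product $\mu$ of measures $\mu_I$.

### 4.2 Disjoint competitors

For a word $w$ of length $\ell$, let
$$B(w)=\max_\pi\exp\big(\tfrac12z\cdot(S(\pi)-S(w))\big).$$
Here $\pi$ ranges over the $\ell$-step directed paths that start where $\gamma$ starts and never meet it again. The vector $S(\pi)$ consists of the weight of $\pi$ and the first $d$ coordinates of its displacement.

The function $B$ is increasing in the backgrounds. Dropping the avoidance constraint and summing over endpoints gives $B^\circ\le Z_\ell(z/2)e^{-z\cdot S/2}$. By (4.2), $\int e^{-z\cdot S/2}d\mu_\ell=Z_\ell(z/2)e^{-\ell\Lambda}$. So (4.1) yields
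$$B^\circ\le Ce^{\ell(\Lambda-\kappa)/2}e^{-z\cdot S/2},\qquad\int e^{-z\cdot S/2}\,d\mu_\ell\le Ce^{-\ell(\Lambda+\kappa)/2}.\tag{4.5}$$
Together with (4.4), this gives
$$\int B\,d\mu_\ell\le Ce^{-\kappa\ell}.\tag{4.6}$$
Removing the last step of a bypass shows that
$$\text{a bypass over }(i,j]\text{ forces }B(w|_{(i,j-1]})\ge e^{-\|\theta\|}.\tag{4.7}$$
This uses only that the undecorated weight of the bypass is at least that of $\gamma$.

**Lemma 6.** There is $C_0$ such that $1\le M_n\le C_0$ for all $n$.

*Proof.* Take $F=1$ in (4.2), and let $x^*$ maximize $\lambda G(x)+\theta\cdot\bar x$ on level $n$. By (2.1), the sites with $\|x-x^*\|_\infty\le R$ contribute at most $(2R+1)^d$.

For any other $x$, the paths $\Gamma(x)$ and $\Gamma(x^*)$ last meet at a level $n-\ell$ with $\ell>R$. Their weights up to that meeting are equal. By the choice of $x^*$, the last $\ell$ letters of $w(x)$ therefore form a word with $B\ge1$. By (4.3) and (4.6),
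$$M_n\le(2R+1)^d+\sum_{R<\ell\le n}Ce^{-\kappa\ell}M_{n-\ell}.$$
Choose $R$ with $\sum_{\ell>R}Ce^{-\kappa\ell}\le\frac12$. Induction gives $M_n\le2(2R+1)^d$. ∎

## 5. Exchanging tails

Let $w,w'$ be words on intervals $I,I'$ that both contain a *window* $(u,u+2mL]$. Put $\mu=\mu_I\otimes\mu_{I'}$. Divide the window into $m$ *cells* of length $2L$. The *marks* are the positions $u+(2i-1)L$ for $1\le i\le m$. Cutting $\mathbb Z$ just before each mark produces $m+1$ pieces.

Fix a threshold $\tau$ in the space of decorated weights. The law of $\sigma$ has no atoms, so $\mathbb P(\sigma<\tau)$ can be made positive and arbitrarily small.

A *hybrid* of $(w,w')$ is any word obtained as follows.

* On each piece, use either the letters of $w$ or those of $w'$.
* At each mark, replace the step by an arbitrary step, and replace the core weight $\sigma(0)$ by $\min(\sigma(0),\tau)$.

A mark is *clear* if no hybrid has a bypass over an interval containing it. It is *free* if it is clear and the core weight of $w$ there is at least $\tau$.

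**Proposition 7.** For every $\tau$ with $\mathbb P(\sigma<\tau)$ positive and small enough, there are $L,c,C$ such that, for all $m,u,I,I'$ as above,
$$\mu(\text{there are fewer than }cm\text{ free marks})\le Ce^{-cm}.$$

*Proof.* For an interval $K$, put $\mu^K=\mu_{K\cap I}\otimes\mu_{K\cap I'}$. Suppose that $K_1,\dots,K_s$ are disjoint intervals and that $F_t\ge0$ depends only on the letters in $K_t$. Then (4.3) and Lemma 6 give
$$\int\prod_tF_t\,d\mu\le C_0^{2(s+1)}\prod_t\int F_t\,d\mu^{K_t}.\tag{5.1}$$
Let $E_K$ be the event that some hybrid has a bypass over $K$. It depends only on the letters in $K$, and it is increasing in the backgrounds.

*Step 1: one interval.* We claim that if $K$ has length $\ell$ and contains $q$ marks, then
$$\mu^K(E_K)\le\int(\mathbf 1_{E_K})^\circ\,d\mu^K\le C_1^{q+1}e^{-\kappa\ell},\tag{5.2}$$
where $C_1\ge1$ depends on $\tau$ but not on $L$.

The first inequality is (4.4). For the second, note that the restriction of a hybrid to $K$ is specified by one of at most $2^{q+1}D^q$ choices. Fix one, and let $\tilde w$ be the resulting word on $K$ with its last letter removed. Fresh backgrounds for $w,w'$ give i.i.d. backgrounds for $\tilde w$. By (4.7) and (4.5), this choice contributes at most
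$$Ce^{\ell(\Lambda-\kappa)/2}\int e^{-z\cdot S(\tilde w)/2}\,d\mu^K .$$

Using (4.3), cut $K$ into its marks, its last position, and at most $q+1$ remaining runs. The integral is then at most a product of the following factors.

* A part of $w$ or $w'$ not used in $\tilde w$ contributes at most $C_0$.
* A used run of length $l$ contributes at most $Ce^{-l(\Lambda+\kappa)/2}$, by (4.5).
* A used mark contributes at most $C\,\mathbb Ee^{\lambda\omega-\lambda\min(\omega,\tau_1)/2}<\infty$, where $\tau_1$ is the first coordinate of $\tau$.

There are $O(q+1)$ factors, and the used runs have total length between $\ell-q-1$ and $\ell$. This proves (5.2).

*Step 2: one cell.* For a mark $k$, let $N_k$ be the event that the core weight of $w$ at $k$ is at least $\tau$ and that no $E_K$ with $k\in K$ and $|K|\le L$ occurs. This event depends only on the cell $\mathcal C$ of $k$, and it is decreasing in the backgrounds.

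Put $\delta=1/(8C_0^2)$. We claim that there are $R$ and $p>0$, independent of $L$, such that for $L\ge R$,
$$\mu^{\mathcal C}\big((\mathbf 1_{N_k})^\circ<p\big)\le\delta.\tag{5.3}$$
Consider three events, each determined by the cores:

(a) the core weight of $w$ at $k$ is less than $\tau$;

(b) $\sum_{K\ni k,\ R<|K|\le L}(\mathbf 1_{E_K})^\circ>\frac12$;

(c) some core weight of $w$ or $w'$ at distance less than $R$ from $k$ is less than $\tau'$.

Event (a) has mass at most $C_0^3\mu_1(\sigma(0)<\tau)$. This is at most $\delta/3$ when $\mathbb P(\sigma<\tau)$ is small, and this is our only requirement on $\tau$. By (5.1) and (5.2), event (b) has mass at most $2C_0^4C_1^2\sum_{\ell>R}\ell e^{-\kappa\ell}$. Choose $R$ to make this at most $\delta/3$. Then choose $\tau'\le\tau$ with $\mathbb P(\sigma<\tau')$ positive and so small that (c) has mass at most $\delta/3$.

Fix cores for which none of (a)–(c) holds. Consider the event that, in both words, all background weights $\sigma_i(y)$ with $k-R<i<k+R$ and $\|y\|_\infty\le R$ are less than $\tau'$. This event is decreasing, and its probability $p_0>0$ does not depend on $L$. It excludes every $E_K$ with $k\in K$ and $|K|\le R$, because all core weights of hybrids on such $K$ are at least $\tau'$. Since (b) fails, Harris's inequality gives $(\mathbf 1_{N_k})^\circ\ge p_0/2=:p$. This proves (5.3).

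*Step 3: many of the events $N_k$ occur.* Put $s=\lceil m/2\rceil$. By (5.1) and (5.3), the event that at least $s$ marks have $(\mathbf 1_{N_k})^\circ<p$ has mass at most
$$2^mC_0^{2(s+1)}\delta^s\le C_0^22^{-s}.$$

Fix cores outside this event. Under fresh backgrounds the $N_k$ are independent, and the sum of their probabilities is at least $pm/2$. By Chernoff's bound, the probability that fewer than $pm/4$ of them occur is at most $e^{-pm/16}$. This last event is increasing in the backgrounds. So (4.4) gives
$$\mu(\text{fewer than }pm/4\text{ of the }N_k\text{ occur})\le Ce^{-cm}.\tag{5.4}$$

*Step 4: long bypasses cover few marks.* Call a mark *covered* if it lies in some $K$ with $|K|>L$ for which $E_K$ occurs. Suppose that at least $pm/8$ marks are covered. Take a minimal subfamily of these intervals covering those marks, and order it by left endpoint. The odd-numbered intervals are pairwise disjoint, and so are the even-numbered ones.

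Hence there are disjoint intervals $K_1,\dots,K_s$ of length greater than $L$, containing $q_1,\dots,q_s\ge1$ marks, such that all the $E_{K_t}$ occur and $\sum_tq_t\ge pm/16$. By (5.1) and (5.2), for a given such family this has mass at most
$$C_0^2e^{-m}\prod_t\big(C_0^2C_1^2e^{16/p}\big)^{q_t}e^{-\kappa|K_t|}.$$

Note that $q_t\le1+|K_t|/(2L)$. Sum over families, assigning each interval to its first mark. The total is at most $C_0^2e^{-m}(1+\eta)^m$, where
$$\eta=\sum_{\ell>L}\ell\,\big(C_0^2C_1^2e^{16/p}\big)^{1+\ell/(2L)}e^{-\kappa\ell}.$$
Since $C_1$ and $p$ do not depend on $L$, we can fix $L\ge R$ so large that $\eta\le1$. The total is then at most $C_0^2(2/e)^m$.

A mark $k$ is free if $N_k$ occurs and $k$ is not covered. Together with (5.4), this gives at least $pm/8$ free marks outside a set of mass $Ce^{-cm}$. ∎

**Lemma 8 (exchange).** Let $I=(i,j]$ and $I'=(i',j']$. Exchange the tails of $w$ and $w'$ from the first clear mark onwards. This maps $\mu_{(i,j]}\otimes\mu_{(i',j']}$ to $\mu_{(i,j']}\otimes\mu_{(i',j]}$, when both measures are restricted to pairs having a clear mark. It preserves $S(w)+S(w')$.

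*Proof.* The exchange does not change the set of hybrids. So it does not change the first clear mark $k$, and it is its own inverse.

It takes geodesic pairs to geodesic pairs. Indeed, a bypass in a new word over an interval not containing $k$ would be a bypass in $w$ or $w'$. A bypass over an interval containing $k$ would survive the lowering of the core weights at the marks, and $k$ would not be clear.

Finally, for each value of $k$ the exchange is a permutation of letters. It therefore preserves the product measure, the total length and the total increment. ∎

## 6. Analyticity and Gaussian estimates

**Proposition 9.** On a complex neighbourhood of $z_0$, the function $\Lambda$ has a holomorphic extension, and uniformly there
$$Z_n(z)=\mathsf A(z)\,e^{n\Lambda(z)}\big(1+O(e^{-cn})\big),$$
where $\mathsf A$ is holomorphic and nonvanishing.

*Proof.* Take $z=z_0$ in the definition of $\mu_n$. For small $\zeta\in\mathbb C^D$, put
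$$F_n(\zeta)=\int e^{\zeta\cdot S}d\mu_n=Z_n(z_0+\zeta)e^{-n\Lambda(z_0)}.$$
Apply Lemma 8 to the intervals $(0,n]$ and $(-1,n-1]$, with a maximal window inside $(0,n-1]$. The exchanged words have lengths $n-1$ and $n+1$. So in $F_n^2-F_{n-1}F_{n+1}$, the contributions of pairs with a clear mark cancel. By Proposition 7, the remaining pairs have mass at most $Ce^{-cn}$.

For any $\varepsilon>0$, submultiplicativity and continuity give $F_l(2\operatorname{Re}\zeta)\le Ce^{\varepsilon l}$ for all $l$, provided that $\zeta$ is small enough. By the Cauchy–Schwarz inequality, there are $c_2,C_2>0$ such that, near $\zeta=0$,
$$|F_n^2-F_{n-1}F_{n+1}|\le C_2e^{-c_2n}.$$
Put $q_n=F_{n+1}/F_n$. Whenever the denominators are nonzero,
$$|q_n-q_{n-1}|\le\frac{C_2e^{-c_2n}}{|F_nF_{n-1}|}.\tag{6.1}$$
Since $1\le F_n(0)\le C_0$, the sequence $q_n(0)$ converges, and its limit must be $1$.

Choose $\eta\in(0,\frac12)$ with $(1-\eta)^{-2}\le e^{c_2/2}$. Choose $n_0$ such that $|q_{n_0}(0)-1|<\eta/2$ and $\sum_{n>n_0}4C_2e^{-c_2n/2}\le\eta/2$. On a small ball about $0$ we then have $|F_{n_0}|\ge\frac12$ and $|q_{n_0}-1|\le\eta/2$.

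We show by induction that $|q_n-1|\le\eta$ on this ball for all $n\ge n_0$. If this holds up to $n-1$, then $|F_{n-1}|$ and $|F_n|$ are at least $\frac12(1-\eta)^n$. So (6.1) gives $|q_n-q_{n-1}|\le4C_2e^{-c_2n/2}$. Summing these bounds completes the induction.

Thus $q_n$ converges uniformly and exponentially fast to a holomorphic function $q$ with $|q-1|\le\eta$. Consequently
$$F_nq^{-n}=F_{n_0}q^{-n_0}\prod_{n_0\le j<n}(q_j/q)$$
converges uniformly and exponentially fast to a nonvanishing holomorphic function. For real $\zeta$ this forces $\Lambda(z_0+\zeta)=\Lambda(z_0)+\log q(\zeta)$, which gives the extension. ∎

Let $P_n=\mu_n/M_n$, with expectation $E_n$. Put $\mathbb T=\mathbb R\times[-\pi,\pi]^d$ in the non-lattice case, and $\mathbb T=[-\pi/h,\pi/h]\times[-\pi,\pi]^d$ in the lattice case.

**Lemma 10.** For each compact $\mathcal K\subset\mathbb T$ there are $c,C$ with the following property. If $\Psi$ depends only on the first $k$ letters and $|\Psi|\le1$, then
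$$\big|E_n[\Psi e^{is\cdot S}]\big|\le Ce^{-c(n-k)\|s\|^2}\qquad(s\in\mathcal K).$$

*Proof.* Let $X,X'$ be independent increments with law $P_1$. The weight and the step are independent, every step has positive probability, and the law of the weight is equivalent to that of $\omega$. So $X$ has nondegenerate covariance, and its characteristic function has modulus less than one on $\mathbb T\setminus\{0\}$. Hence
$$E[1-\cos(s\cdot(X-X'))]\ge c\|s\|^2\qquad(s\in\mathcal K).$$

Let $\chi_\tau$ be the characteristic function of $X$ conditioned on $\sigma(0)\ge\tau$. Since $1-\cos u\le u^2/2$,
$$1-|\chi_\tau(s)|^2\ge c\|s\|^2-\tfrac12\|s\|^2E\big[\|X-X'\|^2;\ \text{one of the core weights is less than }\tau\big].$$
Choose $\tau$ so that the right side is at least $c\|s\|^2/2$ and Proposition 7 applies.

Take two independent words $w,w'$ with law $P_n$, and a maximal window inside $(k,n]$. Let $F$ be the set of free marks. Change the cores of $w$ on $F$ arbitrarily, keeping their weights at least $\tau$. This changes neither the set of hybrids nor $F$. The word also remains geodesic: a bypass over an interval missing $F$ would have been present before, and one over an interval meeting $F$ would give a bypass in a hybrid.

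Now condition on $F$, on $w'$, and on all of $w$ except its cores on $F$. By the product form of the density, the increments on $F$ are conditionally i.i.d. with characteristic function $\chi_\tau$. The conditioning determines $\Psi$. So Proposition 7 gives
$$\big|E_n[\Psi e^{is\cdot S}]\big|\le E\,|\chi_\tau(s)|^{\#F}\le Ce^{-c(n-k)}+Ce^{-c(n-k)\|s\|^2}.$$
Since $\mathcal K$ is bounded, the first term can be absorbed in the second. ∎

Let $\Sigma$ be the Hessian of $\Lambda$ at $z_0$. Let $\mathbb B$ be Brownian motion in $\mathbb R^D$ with covariance $\Sigma$, and write $S_k=X_1+\dots+X_k$.

**Lemma 11.** The matrix $\Sigma$ is positive definite. If $z_n\to z_0$, then under $P_n$ with parameter $z_n$, the process
$$\mathbb B_n(u)=n^{-1/2}\big(S_{\lfloor nu\rfloor}-\lfloor nu\rfloor\nabla\Lambda(z_n)\big),\qquad0\le u\le1,$$
converges to $\mathbb B$ in finite-dimensional distributions.

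*Proof.* We have $E_le^{is\cdot S}=Z_l(z_n+is)/Z_l(z_n)$. Suppose that $l/n\to u>0$. By Proposition 9 and Taylor expansion,
$$n^{-1/2}(S-l\nabla\Lambda(z_n))\Rightarrow N(0,u\Sigma)\quad\text{under }P_l.\tag{6.2}$$
Comparison with Lemma 10 gives $e^{-s\cdot\Sigma s/2}\le Ce^{-c\|s\|^2}$ for all $s\in\mathbb R^D$. So $\Sigma$ is positive definite.

For several times, let $w$ have law $P_{n'}$ with $n'\le n$, and suppose that $k/n$ and $(n'-k)/n$ have positive limits. Put $l=2L\lfloor n^{1/4}\rfloor$. Let $w'$ be an independent word with law $P_l$, placed on the window $(k,k+l]$.

Apply Lemma 8 and Proposition 7, recalling that all total masses are at least one. We obtain a coupling of $w$ with two *independent* words: $w^1$ on $(0,k+l]$ with law $P_{k+l}$, and $w^2$ on $(k,n']$ with law $P_{n'-k}$. With probability $1-o(1)$, the word $w$ agrees with $w^1$ on $(0,k]$ and with $w^2$ on $(k+l,n']$.

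By (4.3) and Lemma 6, each increment of each of these words has uniformly bounded first moment. The sums over the window are therefore $o(\sqrt n)$ in probability. So the rescaled sum over $(0,k]$ is asymptotically independent of the later rescaled increments, and it is Gaussian in the limit by (6.2). Apply the same argument to $w^2$, and induct on the number of times. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

By Lemma 4, $J(v)>0$ and a maximizer $z$ exists in $\mathcal U$. By Proposition 9 and Lemma 11, $\Lambda$ is analytic near $z$ with positive definite Hessian. Since $\Lambda$ is convex, the maximizer is unique and is characterized by $\nabla\Lambda(z)=v$. By the inverse function theorem, $z(v)$ is analytic. Hence $J$ is analytic, with gradient $z(v)$ and Hessian $\Sigma(v)^{-1}$.

Let $r\downarrow g(\xi)$, and put $v_0=(g(\xi),\bar\xi)$. By (2.4), $z(r,\bar\xi)$ stays in a compact subset of $[0,\lambda_*)\times\mathbb R^d$. Suppose that it has a limit point $z_0\in\mathcal D$. Since $J>0$, we get $\Lambda(z_0)\le z_0\cdot v_0$. As $g(\xi)<b$, it follows that $z_0\in\mathcal U$. But (2.2) gives
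$$2\Lambda(z_0/2)\ge z_0\cdot v_0\ge\Lambda(z_0),$$
which contradicts Proposition 5. Therefore $\partial_rJ=\lambda(r,\bar\xi)\to0$. Finally, (2.2) gives $J(r,\bar\xi)\le\lambda(r,\bar\xi)(r-g(\xi))$. ∎

### Proof of Theorems 2 and 3

Take $z_0=z(v)$, and use the parameter $z_n=z(v_n)=(\lambda_n,\theta_n)$. Then $n\nabla\Lambda(z_n)=(t_n,\bar x_n)$. Write $W$ for the first coordinate of $S$. We treat the non-lattice case first.

*Local limit theorem.* Let $f$ be continuous and integrable, with compactly supported Fourier transform $\hat f$. Write $s=(s_0,s')$. For bounded $\Psi$, Fourier inversion gives
$$E_l[\Psi f(W-t);\gamma_l=x]=(2\pi)^{-D}\int_{\mathbb T}\hat f(s_0)\,E_l\big[\Psi e^{is\cdot(S-(t,\bar x))}\big]\,ds.\tag{7.1}$$
Take $\Psi=1$ and such an $f$ with $f\ge\mathbf 1_{[0,1]}$. Lemmas 6 and 10 give
$$\sup_{t,x}\ \mu_l\big(W\in[t,t+1],\ \gamma_l=x\big)\le Cl^{-D/2}.\tag{7.2}$$

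Now fix $0<u_1<\dots<u_j<1$ and $a_1,\dots,a_j\in\mathbb R^D$. Let $\mathbb B^0(u)=\mathbb B(u)-u\mathbb B(1)$, and put
$$\Psi_n=\exp\Big(i\sum_ka_k\cdot\mathbb B_n(u_k)\Big),\qquad\Psi_\infty=\exp\Big(i\sum_ka_k\cdot\mathbb B^0(u_k)\Big).$$
In (7.1), take $(l,t,x,\Psi)=(n,t_n,x_n,\Psi_n)$ and replace $s$ by $s/\sqrt n$. Lemma 11 gives pointwise convergence of the integrand, and Lemma 10 gives a Gaussian dominating function. Since $\mathbb B^0$ is independent of $\mathbb B(1)$, we obtain
$$n^{D/2}E_n[\Psi_nf(W-t_n);\gamma_n=x_n]\longrightarrow\frac{E\Psi_\infty}{(2\pi)^{D/2}\sqrt{\det\Sigma}}\int f(y)\,dy.\tag{7.3}$$

For positive measures on $\mathbb R$, convergence on this class of test functions implies vague convergence [7, Ch. 10]. We apply this with the nonnegative weights $1$, $1+\operatorname{Re}\Psi_n$ and $1+\operatorname{Im}\Psi_n$, and use (7.2) to control the tails. It follows that, for each $y_0\ge0$, (7.3) also holds for the functions $e^{-\lambda_ny}\mathbf 1\{y\ge y_0\}$, with limiting integral $e^{-\lambda(v)y_0}/\lambda(v)$.

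In the lattice case, use Fourier inversion on $h\mathbb Z\times\mathbb Z^d$ instead of (7.1). The same argument gives (7.2) and (7.3), with $\int f$ replaced by $h\sum_{y\in h\mathbb Z}f(y)$.

*Undoing the tilt.* By (4.2), for any bounded function $\Psi$ of the word,
$$\mathbb E[\Psi(w(x_n));G(x_n)\ge t_n]=M_ne^{-nJ(v_n)}E_n\big[\Psi e^{-\lambda_n(W-t_n)};\,W\ge t_n,\ \gamma_n=x_n\big].\tag{7.4}$$
By Proposition 9, $M_n\to A(v):=\mathsf A(z(v))$. This function of $v$ is analytic, and it is at least one because $M_n\ge1$.

Taking $\Psi=1$ and using (7.3) proves Theorem 2. Taking $\Psi=\Psi_n\mathbf 1\{W-t_n\ge y_0\}$ proves the joint convergence of the finite-dimensional distributions and the overshoot in Theorem 3.

*Tightness.* Let $Q_n$ be the conditional law of $w(x_n)$. By (7.4) and Theorem 2,
$$dQ_n\le Cn^{D/2}e^{-\lambda_n(W-t_n)}\mathbf 1\{W\ge t_n,\ \gamma_n=x_n\}\,d\mu_n.\tag{7.5}$$
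Let $K\subset(0,n]$ be an interval of length $l\le n/2$. One of its two complementary intervals has length at least $n/4$. Apply (4.3), integrate over that interval using (7.2), and bound the other by Lemma 6. This shows that the $Q_n$-law of the letters in $K$ is at most $C\mu_l$.

For small real $\zeta$, Lemma 6 at the parameter $z_n+\zeta$ gives
$$\int e^{\zeta\cdot(S-lv_n)}d\mu_l\le C_0e^{l(\Lambda(z_n+\zeta)-\Lambda(z_n)-\zeta\cdot v_n)}\le C_0e^{Cl\|\zeta\|^2}.$$
Taking $\zeta=\pm c\,e_i/\sqrt l$, we conclude that
$$\int\|S_{k+l}-S_k-lv_n\|^4\,dQ_n\le Cl^2 .$$
Kolmogorov's criterion gives tightness. This proves parts 1 and 2 of Theorem 3.

*Other maximizing paths.* Any other path of weight $G(x_n)$ differs from $\Gamma(x_n)$ by excursions, each having the same weight as the part of $\Gamma(x_n)$ that it replaces. By (4.3), (4.6), (4.7) and Lemma 6, the existence of such an excursion over a given interval of length $\ell$ has $\mu_n$-mass at most $Ce^{-\kappa\ell}$. By (7.5), the conditional probability that some excursion is longer than $C'\log n$ is at most $Cn^{D/2+1-\kappa C'}$. This tends to zero for large $C'$, which proves part 3. ∎
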